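\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Limit sets of Kleinian groups]
{Limit sets of finitely presented Kleinian groups - a realization problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{30F40, 22E40, 20H10}
\begin{abstract}
In a sphere of dimension at least three, the boundary of an arbitrary domain is contained in the nowhere dense limit set of a finitely presented Kleinian group, although some nowhere dense continua are contained in no such limit set. As an application, we determine which domains with connected exterior are components of the domain of discontinuity of a finitely generated Kleinian group.
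\end{abstract}

\maketitle

\section{Introduction - Background and the main results}

We write ${\rm Mob}(m)$ for the full M\"obius group of $S^m=\mathbf R^m\cup\{\infty\}$, that is, the isometry group of $\mathbf H^{m+1}$. A {\it Kleinian group} is a discrete subgroup $\Gamma<{\rm Mob}(m)$. Its limit set is $\Lambda(\Gamma)$, and $\Omega(\Gamma):=S^m\setminus\Lambda(\Gamma)$. A {\it domain} is a non-empty connected open set. Our results are Theorems (1.5) and (1.6).

If $\Omega(\Gamma)\neq\emptyset$, then $\Lambda(\Gamma)$ is nowhere dense. For $m=2$, finite generation forces much more:

\begin{theorem}
Let $\Gamma<{\rm Mob}(2)$ be a finitely generated non-elementary Kleinian group with $\Omega(\Gamma)\neq\emptyset$.

(1) {\rm ([Ah])} $\Omega(\Gamma)/\Gamma$ has finite hyperbolic area. In particular, every component of $\Omega(\Gamma)$ has an infinite stabilizer.

(2) {\rm (Ahlfors' measure conjecture; [Ca] with [Ag] or [CG])} $\Lambda(\Gamma)$ has Lebesgue measure zero.
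\end{theorem}

For $m\ge3$, Kapovich and Potyagailo [KP] showed that the finiteness theorems of Ahlfors and Sullivan fail. See [Ka, Section 10] for a survey and [IMM] for more recent examples. The groups in [KP] and [IMM] are normal subgroups of geometrically finite groups, so their limit sets are still limit sets of geometrically finite groups. It is also suggested in [Ka, Section 4] that a good structure theory may require groups of finite type. This leaves the following realization problem, of which Ahlfors' measure problem in higher dimensions is one instance.

\begin{question}
Let $m\ge3$, and let $\Gamma$ range over the Kleinian groups with $\Omega(\Gamma)\neq\emptyset$ which are finitely generated, or even virtually of finite type. Which domains occur as components of $\Omega(\Gamma)$? Which compact sets with connected complement occur as subsets of $\Lambda(\Gamma)$?
\end{question}

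The most optimistic guess is that only the obvious obstruction exists, even for sets which separate the sphere:

\begin{question}
Is {\it every} nowhere dense compact subset of $S^m$ contained in such a limit set?
\end{question}

We answer the first question completely for compact sets, and for domains with non-empty connected exterior. We answer the second question in the negative.

\begin{definition}
A Kleinian group $\Gamma$ {\it realizes} a compact set $F\subset S^m$ if
$$\Omega(\Gamma)\neq\emptyset,\qquad F\cap\Lambda(\Gamma)=\partial F,\qquad \gamma(F)\cap F=\emptyset\ \ \text{for all }\gamma\in\Gamma\setminus\{1\}.$$
\end{definition}

One abstract group suffices for all our purposes, namely
$$G:=\langle s_1,s_2,s_3,h\ \vert\ s_1^2=s_2^2=s_3^2=1,\ hd=dh\rangle,\qquad d:=s_3s_2s_1 .$$
It has a subgroup $\langle a,b,h\,\vert\,[[a,b],h]=1\rangle$ of index $2$, which has a finite $2$-dimensional classifying space.

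\begin{theorem}
Let $m\ge3$.

(1) Every compact set $F\subset S^m$ whose complement is a domain is realized by a Kleinian group isomorphic to $G$. In particular, a compact set with connected complement lies in the limit set of a finitely generated Kleinian group with $\Omega\neq\emptyset$ if and only if it is nowhere dense.

(2) There is a nowhere dense continuum in $S^m$ which lies in the limit set of no finitely generated Kleinian group with $\Omega\neq\emptyset$.
\end{theorem}

Part (1) is proved in Section 2 and part (2) in Section 3. As in [KP], we start from a degenerate group acting on a plane in $\mathbf R^m$. Ours is a punctured torus group. Through the results of J\o rgensen [Jo], Akiyoshi [Ak] and Minsky [Mi], its continued fraction supplies infinitely many independent parameters. We adjoin a parabolic element which moves the plane just far enough for the largest isometric spheres to touch. The parameters are then used to steer a chain of limit points along a prescribed curve. Discreteness is proved by ping-pong, in the manner of the Klein-Maskit combination theorems [Ma].

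In Section 4 we deduce the following more concrete statements.

\begin{theorem}
Let $m\ge3$.

(1) Let $V\subset S^m$ be a domain such that $S^m\setminus\overline V$ is also a domain. Then $V$ is a component of $\Omega(\Gamma)$ for some finitely generated Kleinian group $\Gamma$ if and only if $V$ is the interior of $\overline V$. In this case one can take $\Gamma\simeq G$.

(2) There is a Kleinian group $\Gamma\simeq G$ such that infinitely many pairwise inequivalent components of $\Omega(\Gamma)$ have the same boundary.

(3) There is a Kleinian group $\Gamma\simeq G$ whose limit set is nowhere dense and of positive Lebesgue measure.
\end{theorem}

Statements (1) and (2) are Kleinian counterparts of theorems on wandering domains of entire functions, due to Boc Thaler [Bo] and to Mart\'i-Pete, Rempe and Waterman [MRW]. Their proofs use approximation in an infinite dimensional function space, whereas the representations of $G$ form a finite dimensional variety.

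\section{Proof of Theorem (1.5)(1)}

{\bf 1.} We begin with the subgroup $G_0:=\langle s_1,s_2,s_3\rangle$. For the basic facts below, see [ASWY, Chapter 2]. The words of even length in $G_0$ form the fundamental group of a once-punctured torus, and $d^2$ is a loop around the puncture. Every marked punctured torus group extends to a discrete faithful representation $\rho:G_0\to{\rm PSL}(2,\mathbf C)$. We normalize it so that $D:=\rho(d)$ is $z\mapsto z+1$. The stabilizer of $\infty$ is then $\langle d\rangle$.

For $k\in G_0\setminus\langle d\rangle$, the isometric circle of $\rho(k)$ has center $c(k):=\rho(k)^{-1}(\infty)$ and radius $r(k):=1/|y|$, where $y$ is the lower left entry of $\rho(k)$. If $c(k)=c(k')$, then $k\in\langle d\rangle k'$. Otherwise
\begin{equation}
r(kk'^{-1})=\frac{r(k)\,r(k')}{|c(k)-c(k')|}.\tag{A}
\end{equation}

To each slope $\alpha\in\mathbf Q\cup\{\infty\}$ corresponds an involution $s(\alpha)\in G_0$, defined up to conjugation by $\langle d\rangle$, such that $d\,s(\alpha)$ represents the simple closed curve of slope $\alpha$. The involutions of the successive Farey neighbors of $\alpha$ can be chosen in the form
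\begin{equation}
t_j=(d\,s(\alpha))^jt_0\qquad(j\in\mathbf Z).\tag{B}
\end{equation}
Each change of marking by ${\rm SL}(2,\mathbf Z)$ is induced by an automorphism of $G_0$ fixing $d$.

Let $(n_i)_{i\in\mathbf Z}$ be integers $\ge2$. Define vectors by $\xi_{-1}=(0,1)$, $\xi_0=(1,0)$ and $\xi_{i+1}=n_i\xi_i+\xi_{i-1}$. The slope of $(p,q)$ is $p/q$. The slopes $\alpha_i$ of the $\xi_i$ are called {\it pivots}, and they converge to irrational numbers $\nu_\pm$ as $i\to\pm\infty$. For each $i$, a change of marking gives
\begin{equation}
(\alpha_{i-1},\alpha_i,\alpha_{i+1})=(0,\infty,(-1)^in_i),\qquad |\nu_\pm-\alpha_{i\pm1}|\le 1/n_{i\pm1}.\tag{C}
\end{equation}
We use the following known results.

\begin{theorem}
(1) For distinct $\nu_-,\nu_+\in\mathbf R\cup\{\infty\}$, there is a marked punctured torus group with end invariants $(\nu_-,\nu_+)$, unique up to conjugacy. It depends continuously on $(\nu_-,\nu_+)$. If an end invariant is rational, the curve of that slope is parabolic.

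Let now $\rho$ be the group whose end invariants come from a sequence $(n_i)$ as above.

(2) There is a universal constant $C$ such that ${\rm tr}\,\rho(d\,s(\alpha_i))=\pm2\cos\theta_i$, where
\begin{equation}
|{\rm Re}\,(\pi/\theta_i)-n_i|\le C,\qquad C^{-1}\le|{\rm Im}\,(\pi/\theta_i)|\le C.\tag{D}
\end{equation}

(3) The faces of the Ford domain of $\rho$ lie on the isometric hemispheres of the involutions $s(\alpha)$, where $\alpha$ is the slope of $\xi_{i-1}+j\xi_i$ for some $i$ and some $0\le j\le n_i$. Thus the closed half-balls bounded by these hemispheres cover all isometric hemispheres of $\rho$.
\end{theorem}

Part (1) is [Mi, Theorems A and B, Section 3]. Part (2) is the Pivot Theorem [Mi, Theorem 4.1], rewritten by means of (C). Part (3) is J\o rgensen's description [Jo] of the Ford domain, established for two degenerate ends in [Ak]; see also [Gu] for the dual triangulation.

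We shall also need a small computation. Conjugate by a translation so that $c(s(\alpha))=0$. Then $P:=\rho(d\,s(\alpha))$ and $\rho(t_j)$ have the form
$$P=\begin{pmatrix}x&-1/x\\ x&0\end{pmatrix},\qquad
\rho(t_j)=\begin{pmatrix}b_jy_j&-b_j^2y_j-1/y_j\\ y_j&-b_jy_j\end{pmatrix},$$
where $b_j=c(t_j)$ and $y_j={\rm tr}\,\rho(dt_j)$. Since $\rho(t_{j+1})=P\rho(t_j)$ has trace $0$, we get
\begin{equation}
b_{j+1}=P(b_j),\qquad b_j=\frac{y_{j+1}}{xy_j},\qquad \Big(b_j-\frac12\Big)^2=\frac14-\frac1{x^2}-\frac1{y_j^2}.\tag{E}
\end{equation}
The last equation shows that $b_j$ is not a fixed point of $P$.

\begin{lemma}
There is $N_0$ such that the following hold whenever $n_i\ge N_0$ for all $i$.

(1) $r(k)\le0.51$ for all $k\in G_0\setminus\langle d\rangle$.

(2) If $r(k),r(k')>1/2$ and $c(k)\neq c(k')$, then $|c(k)-c(k')|>0.49$.

(3) If $r(k)>1/2$, then $k\in\langle d\rangle s(\alpha_i)\langle d\rangle$ for some $i$.
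\end{lemma}

\begin{proof}
Below, $o(1)$ tends to $0$ uniformly as $N_0\to\infty$. By (D), we have $r(s(\alpha_i))=1/2+o(1)$. Fix $i$ and put $n=n_i$, $\theta=\theta_i$, $x=2\cos\theta$. Number the neighbors of $\alpha_i$ so that $t_0$ and $t_n$ belong to the two adjacent pivots. By (E), we can write
$$b_j=\frac12+\frac12\tan\theta\cot\psi_j,\qquad \psi_j=\psi_0+j\theta,\qquad \frac1{y_j^2}=-\frac{\tan^2\theta}{4\sin^2\psi_j}.$$
Both $y_0^2$ and $y_n^2$ are $4+o(1)$, and $n\theta=\pi+o(1)$. So we may choose $\psi_0$ so that $\psi_0$ and $\pi-\psi_n$ are both of the form $\pm\sqrt{-1}\,\theta(1+o(1))$. Then $|\sin\psi_1|=(\sqrt2+o(1))|\theta|$. For $2\le j\le n/2$ we have
$$|\sin\psi_j|\ge|\sin{\rm Re}\,\psi_j|\ge(2+o(1))|\theta|.$$
The same estimates apply from the other end. Hence $r(t_j)\le 1/(2\sqrt2)+o(1)<1/2$ for $0<j<n$.

By Theorem (2.1)(3), the top of the isometric hemisphere of $k$ lies in the half-ball of one of the involutions $t$ listed there:
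$$|c(k)-c(t)|^2+r(k)^2\le r(t)^2 .$$
This gives (1), and (2) follows from (A). If $r(k)>1/2$, then $t$ belongs to a pivot and $|c(k)-c(t)|<0.11$. So $c(k)=c(t)$ by (2), which proves (3).
\end{proof}

For large $N$, let $\rho_N$ be the group with end invariants $(0,N)$. It is the limit of the groups above as $n_0=N$ and $n_{\pm1}\to\infty$. So the trace of its curve of slope $\infty$ is, up to sign, a number $x_N=2\cos\vartheta_N$, where $\vartheta_N$ satisfies (D) with $N$ in place of $n_i$. Let $\delta_N\in\mathbf C/\mathbf Z$ be the value of $c(s(N))-c(s(0))$ for $\rho_N$.

\begin{lemma}
There are arbitrarily large even numbers $N',N'',N'''$ such that suitable representatives of $\delta_{N'},\delta_{N''},\delta_{N'''}$ in $\mathbf C$ are arbitrarily close to each other and are not collinear.
\end{lemma}

\begin{proof}
Apply (E) to $\rho_N$ and $\alpha=\infty$. The slopes $0$ and $N$ have $y^2=4$, so their centers are among $1/2\pm\sqrt{-1}/x_N$. These centers are distinct, since one is the image of the other under the loxodromic map $P^{N}$. Thus $\delta_N=\pm\sqrt{-1}/\cos\vartheta_N$. Restrict to infinitely many even $N$ with the same sign. By (D), the number
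$$1/\cos\vartheta_N-1=\vartheta_N^2/2+O(N^{-4})$$
has real part of exact order $N^{-2}$ and imaginary part of exact order $N^{-3}$. These numbers tend to $0$ tangentially to the real axis without lying on it. So no line contains infinitely many of them.
\end{proof}

The next proposition is all that we shall use from this paragraph. In it we drop the normalization $D(z)=z+1$.

\begin{proposition}
There is $\mu\in(0,10^{-3}]$ with the following property. For each $\delta>0$ there are $\beta\in\mathbf C$ and a finite $\delta$-dense subset $W$ of the disc $\{|w|\le\mu/2\}$ such that, for any sequences $w_j\in W$ and $\varepsilon_j>0$ $(j\ge0)$, there are a discrete faithful representation $\rho:G_0\to{\rm PSL}(2,\mathbf C)$, a character $\chi:G_0\to\{\pm1\}$ and involutions $\sigma_j\in G_0$ satisfying:

(1) $D=\rho(d)$ is a translation, $\chi(d)=1$, and $\chi(\sigma_j)=-1$ for all $j$.

(2) $\rho(\sigma_j)(z)=a_j-\lambda_j/(z-a_j)$, where $a_0=0$ and
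$$|\lambda_j-1|<\varepsilon_j,\qquad|\beta+a_j-a_{j+1}-w_j|<\varepsilon_j .$$

(3) If $k\in G_0\setminus\langle d\rangle$ lies in no $\langle d\rangle\sigma_j\langle d\rangle$, then $r(k)\le1-20\mu$.

(4) The points $D^l(a_j)$, for distinct pairs $(l,j)$, are at mutual distance $>0.9$.
\end{proposition}

\begin{proof}
Fix an even $N\ge N_0$ so large that $1.96<|x_N|<2$. This is possible by (D). Choose $\mu\le10^{-3}$ with $|x_N|/2<1-20\mu$. Choose $N_1>N$ so that $n_i\ge N_1$ implies $|x_N|\,r(s(\alpha_i))\le1-20\mu$.

Given $\delta$, take $N',N'',N'''\ge N_1$ as in Lemma (2.3), and fix a representative of $\delta_N$. Consider the numbers
$$\omega=x_N(\delta_N+\delta_{M_1}+\dots+\delta_{M_L}),\qquad M_1,\dots,M_L\in\{N',N'',N'''\}.$$
They are the points of an arbitrarily fine affine lattice which lie in a non-degenerate triangle of size proportional to $L$. Take the lattice fine enough, then take $L$ large, and let $\beta$ be the barycenter of the triangle. Then the numbers $\beta-\omega$ of modulus $\le\mu/2$ form a $\delta$-dense set $W$.

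Given $(w_j)$, define $(n_i)$ as follows. Put $n_i=N$ for $i=i_j:=2(L+1)j$, $j\ge0$. At the $L$ even places between $i_j$ and $i_{j+1}$, put numbers $M_1,\dots,M_L$ for which $\omega=\beta-w_j$. At the negative even places, put $N'$. At the odd places, put even numbers $\ge N_1$, to be taken large. Let $\sigma_j:=s(\alpha_{i_j})$.

Let $i$ be even. By (C) and Theorem (2.1)(1), the group $\rho$, marked at $i$, is arbitrarily close to $\rho_{n_i}$ once $n_{i\pm1}$ are large, whatever the other $n$'s are. By (E), the differences $c(s(\alpha_{i\pm1}))-c(s(\alpha_i))$ modulo $\mathbf Z$ are then close to their values for $\rho_{n_i}$. We add up these differences from $i_j$ to $i_{j+1}$. The first and the last together contribute about $\delta_N$. So $c(\sigma_{j+1})-c(\sigma_j)$ is close to $(\beta-w_j)/x_N$ modulo $\mathbf Z$. After replacing the $\sigma_j$ by conjugates under $\langle d\rangle$, it is close in $\mathbf C$. Also, ${\rm tr}^2\rho(d\sigma_j)$ is close to $x_N^2$, and in particular $r(\sigma_j)>1/2$. Each odd place is involved for at most two values of $j$, so we can achieve any prescribed accuracy for every $j$ simultaneously.

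Now conjugate $\rho$ by $z\mapsto x_N(z-c(\sigma_0))$. We obtain (2), and Lemma (2.2) gives (3) and (4). For (4), note that distinct involutions have distinct centers, since $\rho(d^lt)$ has non-zero trace when $t$ is an involution and $l\neq0$.

Finally, the quotient of $G_0$ by the normal closure of $d$ is $(\mathbf Z/2)^2$, and every involution has non-zero image. All $n_i$ are even, so (B) shows that $s(\alpha_{i-1})$ and $s(\alpha_{i+1})$ have the same image. The pivots therefore have at most two images, and some character takes the value $-1$ on both. This gives (1).
\end{proof}

{\bf 2.} From now on $\mu$ is fixed. In this paragraph we construct a model parabolic transformation. Write $\mathbf R^m=\mathbf C\oplus E$, where $\mathbf C=\langle e_1,e_2\rangle$ and $E=\langle e_3,\dots,e_m\rangle$. We let ${\rm O}(E)$ act trivially on $\mathbf C$. The {\it height} of $y$ is ${\rm ht}(y):=\langle y,e_3\rangle$. For a vector $v$, put
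\begin{align*}
Y^-&:=\{|y|\le1-\mu\},& Z^-&:=\{|y|<1+\mu,\ {\rm ht}(y)<1/2\},\\
Y^+&:=Y^--v,& Z^+&:=\{|y|<1+\mu,\ {\rm ht}(y)>-1/2\}-v .
\end{align*}

\begin{lemma}
There are a reflection $\Theta\in{\rm O}(E)$, an element $O\in{\rm O}(E)$ fixing $e_3$, and a vector $v$ with $|v-2e_3|<\mu$, such that
$$T(y):=Ay/|y|^2-v,\qquad A:={\rm diag}(-1,1)\oplus O\Theta,$$
has the following properties.

(1) $T$ is parabolic. Its fixed point $u$ satisfies $|u|=|u+v|=1$ and $|u+e_3|<\mu$.

(2) No proper subspace of $\mathbf R^m$ containing $\mathbf C$ is invariant under the derivative $T'(u)$.

(3) $T^n(Y^+)\subset Z^+$ and $T^{-n}(Y^-)\subset Z^-$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Choose $A'\in{\rm O}(E)$ close to $-I$, with distinct complex eigenvalues. Let $\Theta$ be the reflection exchanging $e_3$ and $A'^{-1}e_3$, and put $O:=A'\Theta$. Then $Oe_3=e_3$ and $O\Theta=A'$. Choose a unit vector $u\perp e_2$ close to $-e_3$, such that $\langle u,e_1\rangle\neq0$ and the $E$-component of $u$ is a cyclic vector for $A'$. Put $v:=Au-u$.

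Then $T(u)=u$, and $M:=T'(u)$ is the orthogonal map $Mx=Ax-2\langle x,u\rangle Au$. The map $\iota(y):=(y-u)/|y-u|^2$ conjugates $T$ to a Euclidean isometry with linear part $M$, which sends $0$ to $\iota(-v)=-Au=Mu$. Thus
$$\iota T\iota^{-1}(x)=M(x+u).$$
Let $f\in e_2^\perp$ be the solution of $f-A^{-1}f=u$. It is close to $u/2$, so $|f|\le1$. From $|u|=1$ we get $\langle f,u\rangle=1/2$, whence $Mf=A(f-u)=f$. So $\iota T\iota^{-1}$ increases $\langle x,f\rangle$ by exactly $1/2$. This proves (1).

Let $X\supset\mathbf C$ be an $M$-invariant subspace. Since $Me_1=-e_1-2\langle e_1,u\rangle Au$, it contains $Au$, and hence $u=-M^{-1}Au$. The formula for $M$ now shows that $X$ is $A$-invariant. By the choice of $u$, it contains $E$. This proves (2).

For (3), consider first the limiting case $A'=-I$, $u=-e_3$, $v=2e_3$. Let $B$ be the closed unit ball. Then $T$ maps $B-v$ into $(B\cap\{{\rm ht}>0\})-v$, and $T^{-1}$ maps $B$ into $B\cap\{{\rm ht}<0\}$. So (3) holds in this case. As $Y^\pm$ are compact and $Z^\pm$ are open, (3) holds for $n\le4/\mu$ if $(A',u)$ is close enough to the limiting case. If $n>4/\mu$ and $y\in Y^\pm$, then $|\iota(y)|\le1/\mu$, so $|\iota T^{\pm n}(y)|\ge n/2-1/\mu>1/\mu$. Thus $|T^{\pm n}(y)-u|<\mu$, which implies $T^{\pm n}(y)\in Z^\pm$.
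\end{proof}

We fix these data, and put
$$Z:=\{|y-u|<\mu\},\qquad T[w](y):=T(y)+w\quad(w\in\mathbf C).$$
Note that $Z\subset Z^+\cap Z^-$ and $Z\cap Y^\pm=\emptyset$.

\medskip
{\bf 3.} In this paragraph we show that products of the maps $T[w]$ can be steered towards any prescribed boundary.

\begin{proposition}
There is $\delta>0$ with the following property. Let $W$ be a $\delta$-dense subset of $\{|w|\le\mu/2\}$, and let $F\subset S^m$ be a non-empty compact set whose complement is a domain. Then there are $w_j\in W$ and neighborhoods $\mathcal N_j$ of $T[w_j]$ in ${\rm Mob}(m)$ $(j\ge0)$ such that, for any choice of $T_j\in\mathcal N_j$, there is $g\in{\rm Mob}(m)$ satisfying:

(1) $T_j\cdots T_i(Y^+)\subset Z^+$ and $(T_j\cdots T_i)^{-1}(Y^-)\subset Z^-$ for $0\le i\le j$.

(2) $T_{j-1}\cdots T_0(gF)\subset Z$ for $j\ge0$, the empty product being the identity.

(3) Every point of $g(\partial F)$ is an accumulation point of the sequence $(T_j\cdots T_0)^{-1}(\infty)$.
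\end{proposition}

Until the end of this paragraph, we use new M\"obius coordinates, in which $u$ is the point at infinity and $T^{-1}\in\tau Q$. Here $\tau$ is the translation by a unit vector $e$, and $Q$ is the stabilizer of $e$ in ${\rm O}(m)$. Note that $Q$ commutes with $\tau$. Let $B_R$ denote the closed ball of radius $R$ about the new origin. Fix $R\ge1$ such that $S^m\setminus B_R\subset Z$. Then $B_R$ contains $Y^\pm$ and the old point at infinity.

The first lemma is an instance of Kalman's rank condition in control theory.

\begin{lemma}
Put $\Phi(w_1,\dots,w_\ell):=(T[w_\ell]\cdots T[w_1])^{-1}$. For some $\ell$, the induced map $\mathbf C^\ell\to{\rm Mob}(m)/Q$ is a submersion at $0$.
\end{lemma}

\begin{proof}
Let $\mathfrak q\subset\mathfrak p\subset\mathfrak g$ be the Lie algebras of $Q$, of the stabilizer of $u$, and of ${\rm Mob}(m)$. Let $\mathfrak c$ be the Lie algebra of the old translations along $\mathbf C$. It suffices to show that the span $X\subset\mathfrak g/\mathfrak q$ of the images of the spaces ${\rm Ad}(T)^n\mathfrak c$ $(n\ge0)$ is all of $\mathfrak g/\mathfrak q$.

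The operator $\Delta:={\rm Ad}(\tau)-1$ on $\mathfrak g/\mathfrak q$ is nilpotent. By the Jordan decomposition it is a polynomial in ${\rm Ad}(T)$, so it preserves $X$. Its image is $\mathfrak p/\mathfrak q$. Indeed, the bracket with the constant field $e$ maps the special conformal fields onto a complement of $\mathfrak q$ in $\mathbf R\oplus\mathfrak{so}(m)$, and it maps $\mathbf R\oplus\mathfrak{so}(m)$ onto the constant fields. By Lemma (2.5)(2), $X$ maps onto the tangent space $\mathfrak g/\mathfrak p$ at $u$. Hence $X+{\rm Im}\,\Delta=\mathfrak g/\mathfrak q$. So $\Delta$ is both surjective and nilpotent on the quotient by $X$, and this quotient is zero.
\end{proof}

Fix such an $\ell$, put $R':=R+\ell+1$, and fix an integer $L>16R'$.

\begin{lemma}
Let $U\subset\mathbf R^m$ be a domain, and let $\mathcal V$ be a neighborhood of the identity in ${\rm Mob}(m)$. There are similarities $S_0,S_1,\dots$ such that:

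(1) $S_n^{-1}S_{n+1}\in\mathcal V\tau^\ell Q$ for all $n$.

(2) The balls $S_n(B_{2R'})$ lie in $U$, and $S_n(B_{2R'})\cap S_{n'}(B_{2R'})=\emptyset$ if $|n-n'|\ge L$.

(3) For each point of the boundary $\partial U$ in $S^m$, some subsequence of the balls $S_n(B_{R'})$ converges to that point.
\end{lemma}

\begin{proof}
We first find a suitable ray. Take a locally finite rectilinear triangulation of $U$ whose simplices have spherical diameters tending to $0$. Remove its $1$-skeleton from $U$, and call the result $U'$. As $m\ge3$, the set $U'$ is a domain, and $\partial U\subset\partial U'$. The $1$-skeleton is connected and its closure contains $\partial U$. So $S^m\setminus U'$ is connected, and so is its open spherical $1/n$-neighborhood $V_n$. By the Mayer-Vietoris sequence of $S^m=U'\cup V_n$, the set $U'\cap V_n$ is connected.

Choose points $p_n\in U'\cap V_n$ accumulating at every point of $\partial U$, and join $p_n$ to $p_{n+1}$ in $U'\cap V_n$. This gives a proper ray in $U'$. Since $m\ge3$, general position turns it into a smooth proper embedding $\varphi:[0,t_\infty)\to U'$ which accumulates at every point of $\partial U$. We parametrize it by arc length, so $t_\infty\le\infty$.

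Let $\varepsilon>0$ be small. Since $\varphi$ is a proper embedding, there is a function $\zeta:[0,t_\infty)\to(0,1]$, locally bounded away from $0$, such that $\zeta(t)<\min(t_\infty-t,\ {\rm dist}(\varphi(t),\mathbf R^m\setminus U))$ and
\begin{align*}
|\varphi'(t')-\varphi'(t)|&\le\varepsilon&&\text{if }|t'-t|\le\zeta(t),\\
|\varphi(t')-\varphi(t)|&\ge\tfrac12\min(|t'-t|,\zeta(t))&&\text{for all }t'.
\end{align*}
Replacing $\zeta(t)$ by $\inf_{t'}(\zeta(t')+|t-t'|)$, we may assume that $\zeta$ is $1$-Lipschitz. Put
$$t_0:=0,\qquad\kappa_n:=\varepsilon\zeta(t_n),\qquad t_{n+1}:=t_n+\ell\kappa_n .$$
Then $t_n$ increases to $t_\infty$. Let $S_n$ be a similarity with $S_n(0)=\varphi(t_n)$ and $S_n(e)=\varphi(t_n)+\kappa_n\varphi'(t_n)$.

The similarity $S_n^{-1}S_{n+1}$ has ratio within $\ell\varepsilon$ of $1$. It sends $0$ to within $\ell\varepsilon$ of $\ell e$, and its orthogonal part moves $e$ by at most $\varepsilon$. So (1) holds for small $\varepsilon$.

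For small $\varepsilon$, the balls $S_n(B_{2R'})$ lie in $U$, and $\kappa_i\ge\kappa_n/2$ whenever $|i-n|\le L$. Let $|n-n'|\ge L$ and $\kappa_n\ge\kappa_{n'}$. Then $|t_n-t_{n'}|$ and $\zeta(t_n)=\kappa_n/\varepsilon$ are both at least $L\kappa_n/2$. Hence
$$|\varphi(t_n)-\varphi(t_{n'})|\ge L\kappa_n/4>4R'\kappa_n ,$$
which proves (2).

Finally, the balls $S_n(B_{R'})$ cover the ray, their radii are bounded, and their doubles lie in $U$. This gives (3).
\end{proof}

\begin{proof}[Proof of Proposition (2.6)]
Choose $\eta\in(0,\mu/2]$, and then a symmetric neighborhood $\mathcal V$ of the identity normalized by $Q$, so that:

(a) Any product $\Pi$ of between $1$ and $L\ell$ maps $T[w]$ with $|w|\le\eta$ satisfies $\Pi(Y^+)\subset Z^+$ and $\Pi^{-1}(Y^-)\subset Z^-$.

(b) Any product $\Pi$ of at most $\ell$ such maps satisfies $\mathcal V\,\Pi^{-1}(B_R)\subset B_{R'}$.

(c) $\mathcal V^2\tau^\ell Q\subset\Phi(\{|w_i|\le\eta/2\})\,Q$.

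\noindent These are possible by Lemma (2.5)(3), by $T^{-1}\in\tau Q$, and by Lemma (2.7) respectively. Choose $\delta\le\eta/2$ so that, on $\{|w_i|\le\eta\}$, changing each $w_i$ by at most $\delta$ multiplies $\Phi$ on the right by an element of $\mathcal V$.

Let $W$ and $F$ be given. We may move $F$ by a M\"obius transformation, so we assume $U:=S^m\setminus F\subset\mathbf R^m$. Take $S_n$ from Lemma (2.8). We choose $w_j\in W$ with $|w_j|\le\eta$, in groups of $\ell$, so that the maps
$$f_j:=S_0\,(T[w_{j-1}]\cdots T[w_0])^{-1}$$
satisfy $f_{n\ell}\in S_nQ\mathcal V$ for all $n$. This holds for $n=0$. If it holds for $n$, then $f_{n\ell}^{-1}S_{n+1}\in\mathcal V^2\tau^\ell Q$. By (c), some $\ell$-tuple $w'$ with entries of modulus $\le\eta/2$ satisfies $f_{n\ell}\Phi(w')\in S_{n+1}Q$. Approximating its entries within $\delta$ by elements of $W$ completes the induction.

Put $K_j:=S_n(B_{R'})$ and $\hat K_j:=S_n(B_{2R'})$, where $n=\lfloor j/\ell\rfloor$. By (b), we have $f_j(B_R)\subset K_j$.

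For $T_j$ near $T[w_j]$, put $f_j':=S_0(T_{j-1}\cdots T_0)^{-1}$ and $g_j:=f_j'f_j^{-1}$. Then
$$g_j^{-1}g_{j+1}=f_j\,T_j^{-1}T[w_j]\,f_j^{-1},$$
which depends on $T_j$ alone. So we can choose the $\mathcal N_j$ so small that the following three conditions hold for all $T_j\in\mathcal N_j$. First, (1) holds for products of at most $L\ell$ factors; here each index occurs in only finitely many of the open conditions (a). Second, $g_j$ converges to some $g_\infty\in{\rm Mob}(m)$. Third, for $i\le j\le\infty$, the map $g_i^{-1}g_j$ moves every point by less than the spherical distance from $K_i$ to $S^m\setminus\hat K_i$.

By the third condition, $f_i'(B_R)\subset g_i(K_i)$ is disjoint from $g_j(S^m\setminus\hat K_i)$ for $i\le j\le\infty$. If $j-i>L\ell$, then $K_j\cap\hat K_i=\emptyset$, so $f_i'(B_R)\cap f_j'(B_R)=\emptyset$. Hence $T_{j-1}\cdots T_i=f_j'^{-1}f_i'$ and its inverse both map $B_R$ into $Z$. This completes the proof of (1).

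Put $g:=S_0^{-1}g_\infty$. Since $F\cap\hat K_j=\emptyset$, we have $g_\infty(F)\cap f_j'(B_R)=\emptyset$, which gives (2). The map $(T_{j-1}\cdots T_0)^{-1}$ sends the old point at infinity into $S_0^{-1}g_j(K_j)$. So (3) follows from Lemma (2.8)(3).
\end{proof}

{\bf 4.} We return to the coordinates of paragraph 2 and define the group. Let $F$ be as in Theorem (1.5)(1). Adding to $F$ a small closed ball disjoint from it keeps the complement connected, and a group which realizes the larger set realizes $F$. So we assume that $F$ has non-empty interior.

Take $\delta$ from Proposition (2.6), then $\beta$ and $W$ from Proposition (2.4), and then $w_j$ and $\mathcal N_j$ from Proposition (2.6). For small $\varepsilon_j\le\mu/2$, take $\rho$, $\chi$ and $\sigma_j$ from Proposition (2.4).

Let $k\in G_0$ act on $S^m$ by the Poincar\'e extension of $\rho(k)$, composed with $\Theta$ if $\chi(k)=-1$. This is an action, because Poincar\'e extensions commute with ${\rm O}(E)$. Let $h$ act by the Euclidean isometry
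$$h(y):=Oy+\beta-v .$$
It commutes with $D$, so we obtain an action of $G$. The map $h$ lowers all heights by ${\rm ht}(v)\in(2-\mu,2+\mu)$. For $k\in G_0\setminus\langle d\rangle$ we have
\begin{equation}
|k(y)-c(k^{-1})|=r(k)^2/|y-c(k)|.\tag{F}
\end{equation}
We say that $k$ has {\it type} $j$ if $k\in\langle d\rangle\sigma_j\langle d\rangle$. Then $|r(k)-1|\le\mu$. If $k$ has no type, then $r(k)\le1-20\mu$. Put
$$w_j':=\beta+a_j-a_{j+1},\qquad J_j(y):=\sigma_j(y+a_j)-a_j,$$
$$H_j(y):=h(y+a_j)-a_{j+1}=Oy+w_j'-v,\qquad T_j:=H_jJ_j .$$
Then $|w_j'|\le\mu$, and $J_j$ is an involution. The map $T_j$ depends continuously on $(\lambda_j,w_j')$, and it equals $T[w_j]$ when $(\lambda_j,w_j')=(1,w_j)$. So we can choose the $\varepsilon_j$ in advance so that $T_j\in\mathcal N_j$ for all $j$. Let $g$ be given by Proposition (2.6).

\begin{lemma}
Let $k,k'\in G_0\setminus\langle d\rangle$ and $n\in\mathbf Z$.

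(1) Suppose that $n\neq0$ and $|h^n(c(k^{-1}))-c(k')|<r(k)+r(k')+8\mu$. Then $n=\pm1$, and there are $j$, $l$ such that $k$ has type $j$, $k'$ has type $j+n$, and
$$c(k^{-1})=D^l(a_j),\qquad c(k')=D^l(a_{j+n}).$$

(2) Let $x\in Z$. Then $|h^n(x)-c(k)|\ge r(k)+5\mu$, unless $n=0$ and $c(k)=0$.
\end{lemma}

\begin{proof}
(1) The right hand side of the hypothesis is at most $2+10\mu$, and at most $2-11\mu$ if $k$ or $k'$ has no type. Comparing heights, we see that $n=\pm1$ and that both have a type. By symmetry, let $n=1$. Write $c(k^{-1})=D^l(a_j)$, so that $h(c(k^{-1}))=D^l(a_{j+1})+w_j'-v$. Then
$$|D^l(a_{j+1})-c(k')|<\sqrt{(2+10\mu)^2-(2-\mu)^2}+2\mu<0.9 .$$
Now apply Proposition (2.4)(4).

(2) We have $|x+e_3|<2\mu$. So $|{\rm ht}(h^n(x))|\ge1-3\mu$ for all $n$, and $|{\rm ht}(h^n(x))|>2$ if $n\neq0,-1$. It remains to treat $c(k)=D^l(a_j)$ with $n=0$ or $-1$. For $n=-1$, the distance in question is $|x-D^l(a_{j+1})-w_j'+v|$. As $a_0=0$, Proposition (2.4)(4) shows in both cases that the $\mathbf C$-component has length at least $0.9-4\mu$, apart from the stated exception. So the distance exceeds $1.3$.
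\end{proof}

{\bf 5.} We finish the proof by ping-pong. Fix $x\in gF\subset Z$, and consider a word
\begin{equation}
k_q\,h^{n_{q-1}}k_{q-1}\cdots h^{n_1}k_1\,h^{n_0},\qquad k_i\in G_0\setminus\langle d\rangle,\quad n_1,\dots,n_{q-1}\neq0 .\tag{G}
\end{equation}
Put $x_1:=h^{n_0}(x)$ and $x_{i+1}:=h^{n_i}k_i(x_i)$. We record the position of the point before and after the $i$-th step by
$$y_i:=x_i-c(k_i),\qquad z_i:=k_i(x_i)-c(k_i^{-1}).$$
If $k_i$ has type $j$, then $z_i=J_j(y_i)$. Call the index $i$ {\it free} if $|y_i|\ge r(k_i)+5\mu$.

Call the pair $(i,i+1)$ a {\it contact} if $(k_i,k_{i+1},n_i)$ satisfies the hypothesis of Lemma (2.9)(1). The contact is {\it ascending} if $n_i=1$ and {\it descending} if $n_i=-1$. By that lemma,
\begin{align*}
y_{i+1}&=H_j(z_i)=T_j(y_i)&&\text{at an ascending contact from type $j$ to type $j+1$},\\
z_{i+1}&=T_j^{-1}(z_i)&&\text{at a descending contact from type $j+1$ to type $j$}.
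\end{align*}
A {\it run} is an interval of indices in which all consecutive pairs are contacts of the same direction. A single index is a run.

We divide $\{1,\dots,q\}$ into successive runs, starting from $1$ and making each run as long as possible, with one exception. If $1$ is not free, then the first run is the longest {\it ascending} run starting at $1$, possibly $\{1\}$, and we call it {\it exceptional}. In that case, Lemma (2.9)(2) gives $n_0=0$, $k_1\in\langle d\rangle\sigma_0$ and $y_1=x$.

\begin{lemma}
Every non-exceptional run of this division begins with a free index.
\end{lemma}

\begin{proof}
Let $[i,i']$ be a run of the division which is exceptional or begins with a free index, and suppose $i'<q$. It suffices to show that $i'+1$ is free. We first claim that
\begin{equation}
|z_{i'}|\le r(k_{i'})+3\mu.\tag{H}
\end{equation}

Suppose that $i$ is free. By (F), $|z_i|<r(k_i)$, which settles the case $i'=i$. If $i'>i$, then $k_i$ and $k_{i'}$ have types, say $j$ and $j'$, and (F) gives
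$$|z_i|\le(1+\mu)^2/(1+6\mu)\le1-3\mu .$$
If the run descends, then $z_i\in Y^-$, so $z_{i'}\in Z^-$ by Proposition (2.6)(1). Thus (H) holds, and ${\rm ht}(z_{i'})<1/2$. If the run ascends, then $y_{i+1}=H_j(z_i)\in Y^+$, and the same proposition gives
$$H_{j'}(z_{i'})=T_{j'}\cdots T_{j+1}(y_{i+1})\in Z^+ .$$
If the run is exceptional, put $j'=i'-1$. Then $H_{j'}(z_{i'})=T_{j'}\cdots T_0(x)\in Z\subset Z^+$ by Proposition (2.6)(2). In the last two cases we get $|z_{i'}|<1+2\mu$ and ${\rm ht}(z_{i'})>-1/2$. This proves (H).

If $(i',i'+1)$ is not a contact, then $i'+1$ is free by (H) and the triangle inequality. If it is a contact, then by maximality the run is exceptional or has $i'>i$, and the contact has the direction opposite to that of the run. The bounds on ${\rm ht}(z_{i'})$ then give $|{\rm ht}(y_{i'+1})|>3/2-\mu$. So $i'+1$ is again free.
\end{proof}

\begin{proposition}
If $\gamma\in G$ and $\gamma(gF)\cap gF\neq\emptyset$, then $\gamma=1$.
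\end{proposition}

\begin{proof}
Let $\gamma(x)=x'$ with $x,x'\in gF$. Put $\pi_j:=\sigma_jh\sigma_{j-1}h\cdots h\sigma_0$. This is a reduced word in the amalgam $G=G_0*_{\langle d\rangle}\langle d,h\rangle$, and multiplication by the fixed element $\gamma$ affects a bounded number of its syllables. So, for large $j$, the element $\pi_j\gamma$ is represented by a word (G) with $q\ge2$, $k_q=\sigma_j$ and $n_{q-1}=1$. Apply this word to $x$. By Proposition (2.6)(2),
$$y_q=T_{j-1}\cdots T_0(x')\in Z .$$
So $q$ is not free. By Lemma (2.10), the last run $[i,q]$ has $i<q$. It ascends, since $n_{q-1}=1$.

Suppose that $i$ is free, and let $j_0$ be the type of $k_i$. As in the proof of Lemma (2.10), $y_{i+1}\in Y^+$. But $y_q=T_{j-1}\cdots T_{j_0+1}(y_{i+1})$, so $y_{i+1}=T_{j_0}\cdots T_0(x')\in Z$. This contradicts $Y^+\cap Z=\emptyset$.

Hence the last run is exceptional. Thus $n_0=0$, $k_1\in\langle d\rangle\sigma_0$, and all consecutive pairs are ascending contacts. By Lemma (2.9)(1), we have $q=j+1$ and $k_i=d^{l_i}\sigma_{i-1}d^{-l_{i-1}}$ for some integers $l_i$ with $l_0=0$. Moreover $l_q=0$, because $c(k_q^{-1})=a_j$. Since $d$ commutes with $h$, the word equals $\pi_j$ in $G$. Therefore $\gamma=1$.
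\end{proof}

The set $gF$ has non-empty interior. So Proposition (2.11) shows that $G$ acts faithfully, that its image $\Gamma$ is discrete, and that the interior of $gF$ lies in $\Omega(\Gamma)$. The parabolic fixed point $\infty$ lies in $\Lambda(\Gamma)$, and hence so do the points
$$(h\pi_j)^{-1}(\infty)=(T_j\cdots T_0)^{-1}(\infty).$$
By Proposition (2.6)(3), $g(\partial F)\subset\Lambda(\Gamma)$. Thus $g^{-1}\Gamma g$ realizes $F$.

If $F$ is nowhere dense, then $F=\partial F$. Conversely, a limit set other than $S^m$ is nowhere dense. This gives the last assertion of Theorem (1.5)(1).

\section{Proof of Theorem (1.5)(2)}

For an open round ball $B\subset S^m$, let $\mathcal H(B)\subset\mathbf H^{m+1}$ be the closed half-space over it. Choose open round balls $B_1,B_2,\dots$ with disjoint closures and dense union, such that $\mathcal H_i:=\mathcal H(B_i)$ satisfy
$${\rm dist}(\mathcal H_i,\mathcal H_j)\ge\max(i,j)\qquad(i\neq j).$$
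To do so, enumerate a countable base of $S^m$, and let $B_i$ be a sufficiently small ball in the first basic open set which misses $B_1,\dots,B_{i-1}$. Then $K:=S^m\setminus\bigcup_iB_i$ is nowhere dense. It is a continuum, being a decreasing intersection of continua.

Suppose that $K\subset\Lambda(\Gamma)$, where $\Gamma$ is finitely generated and $\Omega:=\Omega(\Gamma)\neq\emptyset$. Then $\Omega$ is dense, and each round ball in $\Omega$ lies in some $B_i$. Fix $o\in\mathbf H^{m+1}$ and a finite generating set. Choose $C$ so that each generator moves $o$ by at most $C$, and $o$ is within $C$ of $\mathcal H(B)$ for some ball $B\subset\Omega$. By the invariance of $\Omega$, every point of $\Gamma o$ is then within $C$ of some $\mathcal H_i$.

The balls $B$ for which the hyperplane $\partial\mathcal H(B)$ is within $C$ of $o$ form a compact family. As $\Omega$ is open and dense, there is $C'$ such that each of them is disjoint from a ball $B'\subset\Omega$ with ${\rm dist}(o,\mathcal H(B'))\le C'$. The same holds at every point of $\Gamma o$.

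Suppose that $\partial\mathcal H_i$ is within $C$ of a point of $\Gamma o$. The ball $B'$ obtained from $B=B_i$ lies in some $B_j$ with $j\neq i$. Hence
$$i\le{\rm dist}(\mathcal H_i,\mathcal H_j)\le C+C'.$$
So, for $i>C+C'$, every point of the orbit is at distance more than $C$ from $\partial\mathcal H_i$. Any two points of the orbit are joined by a chain of orbit points with steps of length at most $C$. Therefore the whole orbit lies on one side of $\partial\mathcal H_i$, and it lies inside $\mathcal H_i$ for at most one $i$.

It follows that $\Gamma o$ is within $C$ of the union of finitely many $\mathcal H_i$. So $\Lambda(\Gamma)$ lies in the union of finitely many $\overline{B_i}$. This is impossible, since $K$ contains $\partial B_j$ for every $j$.

\section{Proof of Theorem (1.6)}

We use the following remark: a domain $V\subset\Omega(\Gamma)$ with $\partial V\subset\Lambda(\Gamma)$ is a component of $\Omega(\Gamma)$.

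(1) If $V$ is the interior of $\overline V$, then $\partial V=\partial\overline V$. So it suffices to apply Theorem (1.5)(1) to $F=\overline V$.

Conversely, let $V$ be a component of $\Omega(\Gamma)$. Since $\Omega(\Gamma)$ is dense and $V$ is not, there is another component $V'$. In particular, $\Gamma$ is non-elementary. Suppose that the interior of $\overline V$ is larger than $V$. Then it meets $\Lambda(\Gamma)$, so it contains the attracting fixed point of a loxodromic element $\gamma\in\Gamma$. For large $n$, both $\gamma^n(V)$ and $\gamma^n(V')$ meet $\overline V$, and hence meet $V$. So both are equal to $V$, which is absurd.

(2) The classical construction of the lakes of Wada gives pairwise disjoint domains $V_0,V_1,V_2,\dots$ in $S^2$ with a common boundary. By repeated suspension we obtain such domains in $S^m$. Let $\Gamma\simeq G$ realize $F:=S^m\setminus V_0$. For $i\ge1$, the domain $V_i$ lies in the interior of $F$, and $\partial V_i=\partial F\subset\Lambda(\Gamma)$. So these $V_i$ are components of $\Omega(\Gamma)$. They are pairwise inequivalent, because the translates of $F$ are disjoint.

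(3) Let $X\subset[0,1]$ be a Cantor set of positive length. The set $F:=X\times[0,1]^{m-1}$ is nowhere dense, has positive measure, and has connected complement. Any group realizing $F$ has the required properties.

\end{document}
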